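\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Optimal transport between degenerate densities]{Boundary regularity of optimal transport maps between degenerate densities in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35J96, 35J70, 35J75, 35B65, 49Q22}
\keywords{Optimal transport, Monge--Amp\`ere equation, degenerate densities, obliqueness, boundary regularity}

\begin{abstract}
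We study the optimal transport map between two uniformly convex $C^{1,1}$ domains in $\bR^n$ when the densities vanish like powers of the distances to the boundaries. We prove that the map is uniformly oblique and that its potential splits, to leading order, into a tangential and a normal part at each boundary point. Depending on the exponents, the map is either $C^{1,\lambda}$ up to the boundary or H\"older continuous with an explicit optimal exponent. This extends a planar theorem of Jhaveri and Savin to every dimension. In the proof, tangential second derivatives are estimated first, and normal derivatives are recovered by integrating the equation from the boundary. Obliqueness follows from a volume inequality for sections.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $n\ge2$, and let $X,Y\subset\bR^n$ be bounded convex domains. We denote by $d_X,d_Y$ the distances to their boundaries and by $\nu_X,\nu_Y$ their inner unit normals. The domains are assumed to be $C^{1,1}$ and uniformly convex: for some $\rho>0$,
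\begin{equation}\label{domains}
\begin{gathered}
\text{at each boundary point they have an interior tangent ball of radius $\rho$}\\
\text{and an enclosing tangent ball of radius $1/\rho$.}
\end{gathered}
\end{equation}
Let $f=a\,d_X^\alpha$ in $X$ and $g=b\,d_Y^\beta$ in $Y$ be densities of equal mass, extended by zero, where $\theta\in(0,1)$ and
\begin{equation}\label{densities}
\alpha,\beta\ge0,\quad \alpha+\beta>0,\quad 0<a\in C^\theta(\overline X),\quad 0<b\in C^\theta(\overline Y).
\end{equation}

We are concerned with the boundary behavior of the map $T$ which transports $f$ to $g$ with least quadratic cost. By \cite{Br}, $T=Du$ for a convex solution $u$ of
\begin{equation}\label{main-eqn}
g(Du)\det D^2u=f\quad\text{in }X,\qquad Du(X)=Y.
\end{equation}
If both domains are replaced with $\{x_n>0\}$ and $a,b$ are constant, then \eqref{main-eqn} has solutions of the form
\begin{equation}\label{model}
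P(x)=\tfrac12Ax'\cdot x'+m\,x_n^{1+\gamma},\qquad \gamma:=\frac{1+\alpha}{1+\beta}.
\end{equation}
Our goal is to show that $u$ behaves like such a function at every point of $\partial X$.

We briefly review earlier work. For positive densities, regularity up to the boundary in uniformly convex domains is due to Delano\"e \cite{De}, Urbas \cite{Ur}, and Caffarelli \cite{C96}. Uniform convexity was removed by Chen, Liu, and Wang \cite{CLW}, and rougher convex domains were treated by Savin and Yu \cite{SY} and by Collins and Tong \cite{CT}. Vanishing densities were studied by Jhaveri and Savin \cite{JS}. In every dimension they proved global H\"older continuity for doubling densities and a Liouville theorem for the half-space problem. Under \eqref{domains} and \eqref{densities}, they obtained the boundary expansion of $u$ when $n=2$. Collins and Tong also studied homogeneous degenerate densities on cones and boundaries with flat sides, which arise in K\"ahler geometry. To our knowledge, the problem for curved boundaries has remained open for $n\ge3$.

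We now fix some notation. We write $x=(x',x_n)$ and $B_r^+=B_r\cap\{x_n>0\}$, and subscripts denote partial derivatives. The polar of a convex set $K$ is $K^\circ$. Unless otherwise stated, the positive constants $c,C$ and the small exponents $\kappa$ depend only on the data in \eqref{domains} and \eqref{densities}, and may change from line to line. They never depend on the boundary point under consideration. For numbers, symmetric matrices, or symmetric convex sets, $E\approx F$ means that $E$ lies between $cF$ and $CF$.

\begin{theorem}\label{thm1}
Suppose that \eqref{domains} and \eqref{densities} hold. There is $\lambda>0$ with the following property. Let $x_0\in\partial X$, $\nu=\nu_X(x_0)$, and $\nu^*=\nu_Y(Tx_0)$. Then
\begin{equation}\label{oblique}
\nu\cdot\nu^*\ge c.
\end{equation}
Moreover, there are a symmetric matrix $A\approx I$ on $\nu^\perp$ and a number $m\approx1$ such that
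\begin{equation}\label{expansion}
\begin{split}
\big|u(x)-u(x_0)-Tx_0\cdot(x-x_0)-\tfrac12Ax'\cdot x'&-m\,x_n^{1+\gamma}\big|\\
&\le C\big(|x'|^2+x_n^{1+\gamma}\big)^{1+\lambda}
\end{split}
\end{equation}
whenever $x=x_0+x'+x_n\nu^*\in\overline X$ with $x'\in\nu^\perp$.
\end{theorem}

The expansion yields the following global regularity.

\begin{theorem}\label{thm2}
Suppose that \eqref{domains} and \eqref{densities} hold. Then $d_Y(Tx)\approx d_X(x)^\gamma$ in $X$, and the following statements hold.
\begin{itemize}
\item[(i)] If $\alpha\ge\beta$, then $T\in C^{1,\lambda}(\overline X)$ for some $\lambda>0$.
\item[(ii)] If $\alpha<\beta$, then $|D^2u|\approx d_X^{\gamma-1}$ in $X$. In particular, $T\in C^\gamma(\overline X)$, and $u\in W^{2,q}(X)$ if and only if $q<(1+\beta)/(\beta-\alpha)$.
\end{itemize}
\end{theorem}

\begin{remark}
We make three comments on the scope of these results.
\begin{itemize}
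\item[(i)] Since $d_Y(Tx)\approx d_X(x)^\gamma$, the exponent $\gamma$ in Theorem \ref{thm2}(ii) cannot be improved. In that case part (i) applies to $T^{-1}$.
\item[(ii)] The excluded case $\alpha=\beta=0$ is covered by \cite{C96,CLW}.
\item[(iii)] We do not optimize $\lambda$. We also do not treat negative exponents or domains which are not uniformly convex.
\end{itemize}
\end{remark}

Our approach comes from the work of Dong and Phan \cite{DP} on linear operators modeled on $\Delta+\frac{k}{x_n}D_n$ in a half space. Up to a change of variables, such an operator is the linearization of \eqref{main-eqn} at \eqref{model}. Their idea is to estimate directly only those second derivatives which involve a tangential direction. The remaining terms form a divergence in $x_n$, and integration from the boundary controls $u_n/x_n$ and then $u_{nn}$. Variable coefficients are handled by perturbation. We use this scheme rather than their estimates. Here the normal divergence is $D_n(u_n^{1+\beta})$, and $u_n/x_n^\gamma$ takes the place of $u_n/x_n$. The flat problem was already analyzed in \cite{JS}, where Pogorelov estimates and this quotient also play a role. Section \ref{flat} gives a direct proof of the local statement that we need, using Krylov's method \cite{Kr} for the quotient.

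The main new step is to show that, for $n\ge3$, the curved problem becomes flat at a polynomial rate. This requires \eqref{oblique}. If obliqueness fails, the sections of height $h$ of both potentials have depth comparable to $h^{2/3}$. This scaling is familiar from \cite{C96,CLW}. We exclude it by a lower bound for the mass of sections, which is a version of the monotonicity formula in \cite{CT}. That bound is not sharp for \eqref{model} when $\alpha\ne\beta$, but it is strong enough whenever $\alpha+\beta>0$. We prove it by comparing two Gibbs measures, so that no second derivatives are needed. The uniform density estimate and the tangential estimate follow the strategy of \cite{C96}.

Section \ref{prelim} collects facts about sections and a Pogorelov estimate. Section \ref{flat} treats densities which depend only on the normal variable. Curved domains are studied in Section \ref{curved}, which ends with the proofs of the two theorems.

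\section{Preliminaries on sections and a Pogorelov estimate}\label{prelim}

We use the interior theory of the Monge--Amp\`ere equation without further comment \cite{C90,C92,Fi}. Namely, a strictly convex Alexandrov solution is locally $C^{1,\kappa}$ if the right-hand side lies between positive constants, and locally $C^{2,\kappa}$ if it is also H\"older continuous, with estimates in compactly contained sections. For the basic properties of Brenier maps, see \cite{Vi}.

\subsection{Geometry of sections}
Let $v$ be the potential of $T^{-1}$, with $u(x)+v(Tx)=x\cdot Tx$. We extend both potentials to $\bR^n$ by
\[
u(x)=\sup_{p\in Y}\big(x\cdot p-v(p)\big),\qquad v(p)=\sup_{x\in X}\big(x\cdot p-u(x)\big).
\]
Fix a point of $\partial X$. After translations, we may assume that this point and its image are the origin and that $u(0)=v(0)=0$. Then $u,v\ge0$. Put $\nu=\nu_X(0)$ and
\[
S_h=\{x\in\overline X:u(x)<h\},\qquad S_h^c=\{x\in\bR^n:u(x)<\bar p\cdot x+h\},
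\]
where $\bar p$ is chosen so that $S_h^c$ has barycenter $0$. A star denotes the corresponding object for $v$ and $Y$. The problem is symmetric, so every statement below has a starred version.

Since $d_X$ is concave in $X$, we have $f(x+z)\le Cf(x+z/2)$ for $x\in\overline X$. Thus $f$ is doubling on ellipsoids centered in $\overline X$, and $g$ has the same property. We can therefore use the following results of \cite{JS}, in the form recorded in \cite[Section 2]{CT}.

\begin{proposition}\label{JS}
For doubling densities on convex domains, $u,v\in C^{1,\delta}_{\rm loc}(\bR^n)$, and $Du:\overline X\to\overline Y$ is a homeomorphism with inverse $Dv$. In addition, with $\delta$ and the constants depending on $n$ and the doubling constants:
\begin{itemize}
\item[(i)] $S_h\subset S^c_{Ch}$.
\item[(ii)] For each $t\in(0,1)$ there is $s\in(0,1)$ such that $S^c_{sh}\subset tS^c_h$ for all $h$.
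\item[(iii)] If $S_1^c$ and $(S_1^c)^*$ lie in $B_N$, then the $C^{1,\delta}(B_R)$ norms of $u$ and $v$ are at most $C(N,R)$.
\end{itemize}
\end{proposition}

It is convenient to work with the symmetric convex sets
\[
K_h=\{x:u(x)+u(-x)<h\},\qquad\text{and to put}\qquad d_h=\sup_{x\in K_h}x\cdot\nu .
\]

\begin{lemma}\label{sections}
There is $\sigma\in(0,1/2)$ such that for $h>0$, $t\in(0,1]$, and $N\ge1$,
\begin{gather}
tK_h\subset K_{th}\subset Ct^\sigma K_h,\qquad K_h\cap\overline X\subset S_h\subset CK_h,\label{K1}\\
Du(NK_h)\subset S^*_{C_Nh}\cap C_NhK_h^\circ,\qquad hK_h^\circ\subset CK_h^*.\label{K2}
\end{gather}
\end{lemma}

\begin{proof}
The barycenter condition gives $-S_h^c\subset nS_h^c$, and hence $\frac1nS^c_{h/2}\subset K_h\subset nS_h^c$. Thus \eqref{K1} follows from convexity and Proposition \ref{JS}(i), (ii). In particular $NK_h\subset K_{C_Nh}$. For $x\in NK_h$ and $z\in K_h$, we get
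\[
z\cdot Du(x)\le u(x+z)\le C_Nh,\qquad v(Du(x))\le x\cdot Du(x)\le C_Nh .
\]
This is the first inclusion in \eqref{K2}. Finally, $Du(S_h^c)$ contains the interior of $\bar p+h(S_h^c)^\circ$, which contains a translate of $chK_h^\circ$. Since $Du(S^c_h)\subset S^*_{Ch}\subset CK_h^*$, the second inclusion follows by taking differences.
\end{proof}

As $u$ is Lipschitz and $Y$ contains a ball, $K_1\approx B_1$. Lemma \ref{sections} therefore gives $K_h\subset B_{Ch^\sigma}$ for $h\le1$, as well as
\begin{equation}\label{K3}
T(S_h)\subset S^*_{Ch},\qquad\text{and}\qquad x\cdot Tx\le Cu(x),\quad |x|\le Cu(x)^\sigma\quad\text{in }\overline X.
\end{equation}

\begin{lemma}[Uniform density]\label{density}
There is $h_0>0$ such that the following statements hold for $h\le h_0$.
\begin{itemize}
\item[(i)] $K_h\subset B_{C\sqrt{d_h}}$.
\item[(ii)] $S_h$ contains a translate of $cK_h$ on which $x\cdot\nu\ge cd_h$, $|x|^2\le\frac\rho2\,x\cdot\nu$, and $d_X\ge cd_h$.
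\item[(iii)] $K_h^*\approx hK_h^\circ$ and $ch^{1-\sigma}\le d_h\le Ch^\sigma$.
\item[(iv)] $\int_{S_h}f\approx|K_h|\,d_h^\alpha\approx|K_h^*|\,(d_h^*)^\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $z\in K_h$, $p=Du(z)$, and $x=Dv(p)$. By Lemma \ref{sections}, $p\in S^*_{Ch}$ and $x\in\overline X\cap CK_h$. The enclosing ball gives $|x|^2\le 2x\cdot\nu/\rho$, so $|x|\le C_1\sqrt{d_h}$. Suppose that $|z|>4C_1\sqrt{d_h}$. The point $p$ maximizes $z\cdot p-v(p)$ over $\overline Y$, and $z\neq Dv(p)$. Hence $p\in\partial Y$ and $z-x=-|z-x|\nu_Y(p)$. If $h_0$ is small, then $\nu_Y(p)\cdot\nu^*\ge1/2$, and so
\[
z\cdot\nu^*\le|x|-\tfrac12|z-x|<0.
\]
The same argument applies to $-z$, which is a contradiction.

(ii) Take $z\in\overline{K_h}$ with $z\cdot\nu=d_h$. On the set $t(z/2+K_h/4)\subset K_h$ we have $x\cdot\nu\ge td_h/4$, while $|x|^2\le Ct^2d_h$ by (i). For a small fixed $t$ this gives $|x|^2\le\frac\rho2x\cdot\nu$. The interior ball $\{|x|^2<2\rho\,x\cdot\nu\}$ then shows that $x\in X$ and $d_X(x)\ge\frac34x\cdot\nu$.

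(iii) By the starred version of (ii), $K_h^*\subset C(S_h^*-S_h^*)$. Also $S_h^*\subset Du(S_{Ch})\subset ChK_h^\circ$. With \eqref{K2}, this proves the first claim. The second follows because $K_h$ and $K_h^*$ lie in $B_{Ch^\sigma}$.

(iv) The first relation follows from (ii) and the bound $d_X\le x\cdot\nu\le Cd_h$ in $S_h$. By \eqref{K3}, $\int_{S_h}f\le\int_{S_{Ch}^*}g\le C|K_h^*|(d_h^*)^\beta$. The reverse inequality is the starred version of this one.
\end{proof}

\subsection{Normalized problems}\label{normalized}
For $h\le h_0$, let $L$ be a linear map with $LK_h\approx B_1$, and put
\begin{align*}
u_h(x)&=h^{-1}u(L^{-1}x),& f_h(x)&=d_h^{-\alpha}f(L^{-1}x),\\
v_h(p)&=h^{-1}v(hL^Tp),& g_h(p)&=d_h^{-\alpha}h^n(\det L)^2g(hL^Tp).
\end{align*}
Then $Du_h$ transports $f_h$ to $g_h$. We call the new domains $X_h$ and $Y_h$. By Proposition \ref{JS}(iii) and Lemma \ref{density}(iii), $u_h$ and $v_h$ are bounded in $C^{1,\delta}(B_R)$ for every $R$, uniformly in $h$.

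Let $\phi$ be the signed distance to $\partial X$, positive in $X$. It is concave in $\bR^n$ and satisfies
\begin{equation}\label{phi}
|\phi(x)-x\cdot\nu|\le C|x|^2,\qquad |D\phi(x)-\nu|\le C|x|\qquad\text{near }0.
\end{equation}
Put $\phi_h=\phi(L^{-1}\cdot)/d_h$ and $\phi_h^*=\phi^*(hL^T\cdot)/d_h^*$. By Lemma \ref{density}, these functions are locally uniformly bounded, and
\[
f_h=a_h\phi_h^\alpha\ \text{ in }X_h,\qquad g_h=b_h(\phi_h^*)^\beta\ \text{ in }Y_h,\qquad a_h\approx b_h\approx1 .
\]
The oscillations of $a_h$ and $b_h$ in $B_R$ are at most $C_Rh^\kappa$. Moreover, $B_C$ contains a ball of radius $c$ on which $\phi_h\ge c$ and $u_h\le1$, and another on which $\phi_h^*\ge c$ and $v_h\le1$.

We will truncate this problem as follows. Given $R_0$, take $R\ge R_0$ with $Du_h(B_{R_0})\subset B_{R/2}$, and put $\Omega^*=Y_h\cap B_R$ and $\Omega=Dv_h(\Omega^*)$. Then $\Omega^*$ is convex, and
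\begin{equation}\label{trunc}
X_h\cap B_{R_0}\subset\Omega\subset B_{C_R},\qquad u_h(x)=\sup_{p\in\Omega^*}\big(x\cdot p-v_h(p)\big)\quad\text{for }x\in B_{R_0}.
\end{equation}

\subsection{Second derivatives in a direction of invariance}
The next lemma is Pogorelov's estimate for a log-concave target. Related versions appear in \cite{C96,JS}.

\begin{lemma}\label{pog}
Let $\hat f,\hat g$ be bounded, compactly supported densities, where $\hat g$ is log-concave and $\hat Y$ is the interior of its support. Let $w^*$ be a convex function on $\hat Y$ whose gradient transports $\hat g$ to $\hat f$, and let $w(x)=\sup_{p\in\hat Y}(x\cdot p-w^*(p))$. Suppose that $w^*\le M$ on a ball $B_{1/M}(p_0)\subset\hat Y\cap B_M$.

There is $\bar R=\bar R(M)$ such that, if $\hat f$ is constant in the direction of a unit vector $e$ in $B_{\bar R}$, then
\[
w_{ee}\le C\quad\text{in }\{w<M\}\cap B_M
\]
in the sense of distributions. Here $C$ depends only on $n$, $M$, $\diam\hat Y$, and $\sup\hat g/\hat g(p_0)$.
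\end{lemma}

\begin{proof}
Put $\eta=p_0\cdot x+M^2+M+1-w$. Then $\eta\ge1$ in $\{w<M\}\cap B_M$. Since $w\ge p_0\cdot x+|x|/M-M$, we may choose $\bar R$ so that $\{\eta>0\}\subset B_{\bar R-2}$.

We first reduce to smooth data. Mollify $\hat f$ and add a small constant on a large ball. Convolve $\hat g$ with a narrow Gaussian and restrict it to $\hat Y$. Then normalize the masses. These operations preserve the invariance in $B_{\bar R-1}$ and, by Pr\'ekopa's theorem, the log-concavity. The new potentials are smooth in the large ball because the target is convex \cite{C92}. Their duals converge to $w^*$ uniformly on $\hat Y$, up to constants, by the stability and uniqueness of Brenier maps. Hence the potentials converge to $w$ uniformly.

We may thus assume that $\log\det D^2w=\log\hat f+V(Dw)$ with $V=-\log\hat g$ smooth and convex. Let $(w^{ij})=(D^2w)^{-1}$, $\cL=w^{ij}D_{ij}-V_k(Dw)D_k$, and $e=e_1$. Then
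\[
\cL w_1=0,\qquad \cL w_{11}\ge w^{ik}w^{jl}w_{1ij}w_{1kl},\qquad \cL\eta\ge-n+V(Dw)-V(p_0)\ge-N,
\]
where $N=n+\log(\sup\hat g/\hat g(p_0))$. Consider a maximum point of
\[
G=\log w_{11}+\log\eta+\tfrac12\eta_1^2\quad\text{in }\{\eta>0\}.
\]
By a linear change of variables which keeps $e_1$ as the first basis vector, we make $D^2w$ diagonal at this point. There $w_{11i}/w_{11}=-\eta_i/\eta$ for $i\ge2$, and so
\begin{align*}
0\ge\cL G&\ge\sum_{i,j}\frac{w_{1ij}^2}{w_{11}w_{ii}w_{jj}}-\sum_i\frac{w_{11i}^2}{w_{11}^2w_{ii}}-\frac N\eta-\sum_i\frac{\eta_i^2}{\eta^2w_{ii}}+w_{11}\\
&\ge w_{11}-\frac N\eta-\frac{\eta_1^2}{\eta^2w_{11}}.
\end{align*}
Thus $\eta w_{11}\le N+|\eta_1|$ at the maximum. Since $|\eta_1|\le\diam\hat Y$ everywhere, the lemma follows.
\end{proof}

\section{Densities depending only on the normal variable}\label{flat}

In this section $N\ge1$ and $\mu\in[1/N,N]$ are given, and constants depend only on $n,\alpha,\beta,N$. Let $w$ be a convex function on $\bR^n$ and $w^*$ its Legendre transform. We say that $w$ is a \emph{flat solution} if the following conditions hold.
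\begin{itemize}
\item[(F1)] $\partial w(B_1)\subset B_N\cap\{p_n\ge0\}$, and $w^*$ is finite with $w_n^*\ge0$ a.e.\ in $B_N^+$.
\item[(F2)] $\int_{\partial w(E)}p_n^\beta\,dp=\mu\int_Ex_n^\alpha\,dx$ for all Borel sets $E\subset B_1^+$, and
\[
w_n^\beta\det D^2w=\mu x_n^\alpha\ \text{ a.e.\ in }B_1^+,\qquad \mu(w_n^*)^\alpha\det D^2w^*=p_n^\beta\ \text{ a.e.\ in }B_N^+.
\]
\item[(F3)] $w_{ee}\le N$ in $B_1^+$ and $w^*_{ee}\le N$ in $B_N^+$ for all unit vectors $e\perp e_n$.
\end{itemize}

\subsection{Estimates of normal derivatives}
We begin with a nonlinear counterpart of the integration argument in \cite{DP}.

\begin{lemma}\label{normal}
A flat solution is smooth in $B_1^+$, where it satisfies
\begin{equation}\label{hess}
w_n\approx x_n^\gamma,\qquad D^2w\approx\diag(I_{n-1},x_n^{\gamma-1}).
\end{equation}
\end{lemma}

\begin{proof}
Since $\det D^2w\le w_{nn}\det D_{x'}^2w$, conditions (F2) and (F3) give
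\[
D_n(w_n^{1+\beta})\ge cx_n^\alpha\quad\text{a.e.}
\]
The function $w_n$ is nonnegative and nondecreasing in $x_n$. Integrating from the boundary, we get $w_n\ge cx_n^\gamma$ a.e. In the same way, $w_n^*\ge cp_n^{1/\gamma}$ a.e.\ in $B_N^+$. By convexity, both inequalities hold for all subgradients. Therefore $p_n\approx x_n^\gamma$ whenever $x\in B_1^+$ and $p\in\partial w(x)$.

At almost every point, $H=D^2w$ exists and is invertible, and $H^{-1}=D^2w^*(Dw)$. Let $A$ be the tangential block of $H$, $\omega=A^{-1}(H_{in})_{i<n}$, and $s=\det H/\det A$. Then
\[
H\xi\cdot\xi=A(\xi'+\xi_n\omega)\cdot(\xi'+\xi_n\omega)+s\xi_n^2,
\]
and the tangential block of $H^{-1}$ is $A^{-1}+\omega\otimes\omega/s$. By (F3), $A\approx I$ and $|\omega|^2\le Cs$. Also $s\approx x_n^{\alpha-\beta\gamma}=x_n^{\gamma-1}$. This proves \eqref{hess} almost everywhere. In particular, $w$ is strictly convex in $B_1^+$. By (F2), its Monge--Amp\`ere density lies locally between positive constants. Interior regularity and Schauder estimates show that $w$ is smooth.
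\end{proof}

For $r>0$, put
\[
Q_r(z')=\{|x'-z'|<r,\ 0<x_n<r^{2/(1+\gamma)}\},\qquad Q_r=Q_r(0).
\]
The equation, the bounds \eqref{hess}, and the quotient $w_n/x_n^\gamma$ are preserved by the scaling
\begin{equation}\label{scaling}
\tilde w(x)=r^{-2}w\big(z'+rx',\,r^{2/(1+\gamma)}x_n\big).
\end{equation}

\begin{lemma}\label{quotient}
There is a function $\varrho\approx1$ with $[\varrho]_{C^\kappa}\le C$ on $\{|z'|\le1/2\}$ such that
\[
|w_n/x_n^\gamma-\varrho(z')|\le Cr^\kappa\quad\text{in }Q_r(z')\quad\text{for }r\le c.
\]
\end{lemma}

\begin{proof}
Let $\Phi=\log w_n-\gamma\log x_n$, which is bounded by \eqref{hess}, and let
\[
\cM=w^{ij}D_{ij}+\frac{1+\beta}{w_n}D_n+\frac{w^{nj}}{x_n}D_j .
\]
Differentiating the equation gives $w^{ij}w_{nij}+\beta w_{nn}/w_n=\alpha/x_n$. Using $w^{ij}w_{nj}=\delta_{in}$, we find
\[
\cM\log w_n=\frac{1+\alpha}{x_nw_n},\qquad \cM\log x_n=\frac{1+\beta}{x_nw_n}.
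\]
Hence $\cM\Phi=0$. We show that the oscillation of $\Phi$ decays geometrically in the cylinders $Q_r(z')$. By \eqref{scaling}, we may work in $Q_2$.

Let $s=(1+\gamma)/4$. For $|x'|\le1$ and $x_n\le1$, \eqref{hess} gives
\[
\cM x_n^s\ge s^2w^{nn}x_n^{s-2}\ge cx_n^{-3s},\qquad \big|\cM|x'|^2\big|\le Cx_n^{-2s}.
\]
Thus there is a small fixed $\tau>0$ such that, for every $\varepsilon>0$, the function
\[
F=\tfrac12+\tfrac12(x_n/\tau)^s-|x'|^2+\varepsilon\log(x_n/\tau)
\]
satisfies $\cM F\ge0$ in $\{|x'|<1,\ 0<x_n<\tau\}$. We have $F\le1$ on the top of this cylinder, $F\le0$ on its side, and $F<0$ near its bottom.

Let $\Psi\ge0$ satisfy $\cM\Psi=0$ in $Q_2$. Away from $\{x_n=0\}$, the operator $\cM$ is uniformly elliptic with bounded coefficients. The Krylov--Safonov Harnack inequality gives $\Psi\ge c\Psi(0,\tau)$ on the top. By the maximum principle, $\Psi\ge c\Psi(0,\tau)F$ in the cylinder. Letting $\varepsilon\to0$, we obtain
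\[
\Psi\ge\tfrac c4\Psi(0,\tau)\quad\text{in }\{|x'|\le1/2,\ 0<x_n<\tau\}.
\]
We apply this to $\Phi-\inf_{Q_2}\Phi$ and $\sup_{Q_2}\Phi-\Phi$ and add the results. It follows that $\osc_{Q_{r_1}}\Phi\le(1-c)\osc_{Q_2}\Phi$ for a fixed $r_1>0$. Iteration gives $\osc_{Q_r(z')}\Phi\le Cr^\kappa$, which implies the lemma.
\end{proof}

\subsection{Expansion at the boundary}

\begin{proposition}\label{flat-exp}
Let $w$ be a flat solution. There is a function $P$ of the form \eqref{model}, with $A\approx I$ and $m\approx1$, such that
\[
|w(x)-w(0)-D_{x'}w(0)\cdot x'-P(x)|\le Cr^{2+\kappa}\quad\text{in }Q_r\quad\text{for }r\le c.
\]
\end{proposition}

\begin{proof}
Let $\tilde w$ be given by \eqref{scaling}, with $|z'|\le1/2$ and $r$ small. In $B_{1/2}(e_n)$ we have $D^2\tilde w\approx I$, and $\det D^2\tilde w=\mu x_n^\alpha/\tilde w_n^\beta$ is uniformly Lipschitz. Hence $D^2\tilde w$ is uniformly H\"older continuous near $e_n$. By Lemma \ref{quotient}, $\tilde w_n-\varrho(z')x_n^\gamma\to0$ uniformly there as $r\to0$. By interpolation, $D\tilde w_n(e_n)\to\gamma\varrho(z')e_n$. The equation now shows that
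\[
\det D^2_{x'}w(z',x_n)\to\frac{\mu}{\gamma\varrho(z')^{1+\beta}}\quad\text{as }x_n\to0,
\]
uniformly in $z'$.

The trace $w_0=w(\cdot,0)$ is therefore an Alexandrov solution of $\det D^2w_0=\mu/(\gamma\varrho^{1+\beta})$ in $\{|x'|<1/2\}$, and $D^2w_0\approx I$ by \eqref{hess}. Since $\varrho$ is H\"older continuous, $w_0$ is $C^{2,\kappa}$ near $0$, with a uniform bound. Integrating the estimate of Lemma \ref{quotient} in $x_n$ gives
\[
\Big|w(x)-w_0(x')-\frac{\varrho(0)}{1+\gamma}x_n^{1+\gamma}\Big|\le Cr^{2+\kappa}\quad\text{in }Q_r .
\]
The proposition follows with $A=D^2w_0(0)$ and $m=\varrho(0)/(1+\gamma)$.
\end{proof}

\section{Degenerate densities in curved domains}\label{curved}

We return to the setting of Section \ref{prelim}.

\subsection{Obliqueness}

\begin{lemma}\label{volume}
For $h\le h_0$, we have $d_h^\alpha(d_h^*)^\beta\ge ch^{(\alpha+\beta)/2}$.
\end{lemma}

\begin{proof}
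We regard $v$ as the function $v\circ T$ on $X$, so that $\psi:=x\cdot Tx=u+v$. Put
\[
Z_1(h)=\int_Xe^{-u/h}f\,dx,\qquad Z_2(h)=\int_Xe^{-v/h}f\,dx=\int_Ye^{-v(p)/h}g(p)\,dp .
\]
Let $\langle\cdot\rangle_1$ and $\langle\cdot\rangle_2$ be the averages with respect to $e^{-u/h}f\,dx$ and $e^{-v/h}f\,dx$.

For $t\le1$ we have $tX\subset X$, $d_X(tx)\ge td_X(x)$, and $u(tx)\le tu(x)$. Consequently $\int_{S_{Nh}}f\le CN^{n+\alpha}\int_{S_h}f$ for $N\ge1$. Summing over dyadic $N$, we get
\begin{equation}\label{moments}
Z_1(h)\approx\int_{S_h}f,\qquad\langle u^k\rangle_1\le C_kh^k\quad\text{for }k>0 .
\end{equation}
The same facts give
\[
\int_Xe^{-u/h}d_X^\alpha\,dx\ge t^{n+\alpha}\int_Xe^{-u(tx)/h}d_X^\alpha\,dx ,
\]
with equality at $t=1$. Differentiating at $t=1$ yields
\[
\int_X\big(\psi-(n+\alpha)h\big)e^{-u/h}d_X^\alpha\,dx\le0 .
\]
By \eqref{K3}, $|a-a(0)|\le Cu^\kappa$ and $\psi\le Cu$. We may therefore replace $a(0)d_X^\alpha$ with $f$ and use \eqref{moments} to bound the error. This and the starred version give
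\begin{equation}\label{virial}
\langle\psi\rangle_1\le(n+\alpha)h+Ch^{1+\kappa},\qquad\langle\psi\rangle_2\le(n+\beta)h+Ch^{1+\kappa}.
\end{equation}

The density of the first measure with respect to the second is $e^{(v-u)/h}$, an increasing function of $v-u$. Hence $\langle v-u\rangle_1\ge\langle v-u\rangle_2$. Since $v-u=\psi-2u=2v-\psi$, this reads
\[
2\langle u\rangle_1+2\langle v\rangle_2\le\langle\psi\rangle_1+\langle\psi\rangle_2 .
\]
By \eqref{virial},
\[
h\frac{d}{dh}\log(Z_1Z_2)=\frac{\langle u\rangle_1+\langle v\rangle_2}{h}\le n+\frac{\alpha+\beta}2+Ch^\kappa .
\]
Integrating from $h$ to $h_0$, we obtain $Z_1Z_2\ge ch^{n+(\alpha+\beta)/2}$. On the other hand, \eqref{moments} and Lemma \ref{density} give $Z_1Z_2\approx h^nd_h^\alpha(d_h^*)^\beta$.
\end{proof}

\begin{proposition}\label{obl}
Estimate \eqref{oblique} holds.
\end{proposition}

\begin{proof}
By continuity and compactness, it suffices to exclude $\nu\cdot\nu^*\le0$. Suppose that this inequality holds.

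Since $Du\in\overline Y\subset\{p\cdot\nu^*\ge0\}$, the function $u$ is nonincreasing in the direction $-\nu^*$. Take $x$ in the set given by Lemma \ref{density}(ii). For $0\le s\le c\sqrt{d_h}$,
\[
|x-s\nu^*|^2\le\rho\,x\cdot\nu+2s^2<2\rho\,x\cdot\nu\le2\rho\,(x-s\nu^*)\cdot\nu .
\]
Thus $x-s\nu^*$ lies in $X$, and hence in $S_h$. Taking differences and using \eqref{K1}, we find $c\sqrt{d_h}\,\nu^*\in K_h$. Since $K_h^*\approx hK_h^\circ$, it follows that $\sqrt{d_h}\,d_h^*\le Ch$.

Conversely, $\nu^*/d_h^*\in(K_h^*)^\circ$, so $ch\nu^*/d_h^*\in K_h$. By Lemma \ref{density}(i), $\sqrt{d_h}\,d_h^*\ge ch$. Together with the starred versions, these inequalities give
\[
\sqrt{d_h}\,d_h^*\approx h\approx\sqrt{d_h^*}\,d_h,\qquad\text{that is,}\qquad d_h\approx d_h^*\approx h^{2/3}.
\]
Lemma \ref{volume} now implies $h^{2(\alpha+\beta)/3}\ge ch^{(\alpha+\beta)/2}$ for all small $h$. This is impossible because $\alpha+\beta>0$.
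\end{proof}

\subsection{Approximation by flat solutions}

\begin{lemma}\label{tangential}
Let $\varepsilon=\sigma/4$. For $h\le h_0$, $K_h$ contains $\nu^\perp\cap B_{ch^{1/2+\varepsilon}}$.
\end{lemma}

\begin{proof}
We claim that there is $c_0>0$ with the following property. For each $t\in(0,1)$ there is $\eta>0$ such that
\begin{equation}\label{claim}
h\le\eta,\quad\xi\in K_h\cap\nu^\perp,\quad|\xi|^2\le\eta d_h\quad\Longrightarrow\quad c_0\sqrt t\,\xi\in K_{th}.
\end{equation}

Suppose that \eqref{claim} fails for some $t$ along a sequence of boundary points, heights $h\to0$, and vectors $\xi$ with $|\xi|^2/d_h\to0$. Consider the normalized problems of Section \ref{normalized}, and put $\zeta_h=L\xi$. Then $|\zeta_h|\le C$. By \eqref{phi} and Lemma \ref{density}(i),
\[
|\zeta_h\cdot D\phi_h|\le C_R|\xi|/\sqrt{d_h}\to0\quad\text{in each }B_R .
\]
Along a subsequence, $\zeta_h\to\zeta$, the functions $u_h,v_h,\phi_h,\phi_h^*$ converge locally uniformly, and $a_h,b_h$ converge to constants. The limit of $f_h$ is constant in the direction $\zeta$. The limit of $g_h$ is log-concave, because $\phi_h^*$ is concave and $\beta\ge0$.

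Truncate as in \eqref{trunc} with a large fixed $R_0$, and pass to the limit. We obtain a problem as in Lemma \ref{pog}, whose source density is constant in the direction $\zeta$ in $B_{R_0}$ and whose potential $w$ equals $\lim u_h$ there. The last ball described in Section \ref{normalized} supplies $p_0$ and $M$, with bounds independent of the sequence and of $R_0$. Choosing $R_0\ge\bar R(M)$, we get $w_{\zeta\zeta}\le C$ in $B_1$. Since $w(0)=0$,
\[
w(s\zeta)+w(-s\zeta)\le Cs^2\quad\text{for }0\le s\le c .
\]
If $c_0$ is small, independently of $t$, the right-hand side is at most $t/2$ for $s=c_0\sqrt t$. Then $c_0\sqrt t\,\xi\in K_{th}$ far along the sequence, a contradiction.

Now fix $t$ with $t^\varepsilon\le c_0$. By Lemma \ref{density}(iii), there is $h_1\le\min\{\eta,h_0,1\}$ such that $h\le\eta d_h$ for $h\le h_1$. Choose $c_1\le1$ so that the lemma holds at $h_1$ with the constant $c_1$. By \eqref{claim} and induction, it holds with the same constant at all heights $t^kh_1$. The other heights follow from \eqref{K1}.
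\end{proof}

From now on we use the coordinates $x=x'+x_n\nu^*$, $x'\in\nu^\perp$, and the dual coordinates $(p',p_n)$, where $p_n=p\cdot\nu^*$. By Proposition \ref{obl}, the change of coordinates and its inverse are uniformly bounded. The tangent planes of both domains become horizontal.

\begin{lemma}\label{flatness}
The map $L$ in Section \ref{normalized} can be chosen of the form $L(x',x_n)=(L'x',lx_n)$. For this choice there are numbers $a_0\approx b_0\approx1$ such that, for every $R$ and all small $h$,
\begin{gather*}
B_R\cap\{x_n>C_Rh^\kappa\}\subset X_h\subset\{x_n>0\},\qquad|f_h-a_0x_n^\alpha|\le C_Rh^\kappa\ \text{ in }X_h\cap B_R,\\
B_R\cap\{p_n>C_Rh^\kappa\}\subset Y_h\subset\{p_n>0\},\qquad|g_h-b_0p_n^\beta|\le C_Rh^\kappa\ \text{ in }Y_h\cap B_R.
\end{gather*}
\end{lemma}

\begin{proof}
Take $x\in S_h$ with $d_X(x)\ge cd_h$. As $u_n\ge0$, the point $x-se_n$ lies in $S_h$ for $0\le s\le cd_h/2$. Hence $cd_he_n\in K_h$, and
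\[
K_h\approx(K_h\cap\{x_n=0\})\times(-d_h,d_h).
\]
We can thus take $L$ of the stated form with $l\approx1/d_h$. By duality, $d_hd_h^*\approx h$.

The starred version of Lemma \ref{tangential} and duality give $|x'|\le Ch^{1/2-\varepsilon}$ on $K_h$. By Lemma \ref{density}(iii),
\[
\frac{(\diam K_h)^2}{d_h}\le C\Big(\frac{h^{1-2\varepsilon}}{d_h}+d_h\Big)\le Ch^{\sigma/2},
\]
and the same holds for $K_h^*$. By \eqref{phi}, the functions $\phi_h$ and $\phi_h^*$ differ in $B_R$ by at most $C_Rh^{\sigma/2}$ from multiples of $x_n$ and $p_n$, with coefficients comparable to $1$. The lemma follows.
\end{proof}

\begin{lemma}\label{approx}
For all small $h$ there is a flat solution $w$, with $N\le C$, such that $|u_h-w|\le Ch^\kappa$ in $B_1$.
\end{lemma}

\begin{proof}
Let $R_0$ be a large constant to be chosen, and let $R,\Omega,\Omega^*$ be as in \eqref{trunc}. Put
\[
\hat g=b_0p_n^\beta\mathbf 1_{B_R^+},\qquad\hat f=\hat a_0x_n^\alpha\mathbf 1_{\Omega\cup B_{R_0}^+},
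\]
where $\hat a_0$ is chosen so that the masses agree. By Lemma \ref{flatness}, $|\hat a_0-a_0|\le Ch^\kappa$, and
\[
\|\hat f-f_h\mathbf 1_\Omega\|_{L^1}+\|\hat g-g_h\mathbf 1_{\Omega^*}\|_{L^1}\le\epsilon:=Ch^\kappa .
\]
Let $w^*$ be the convex potential on $B_R^+$ transporting $\hat g$ to $\hat f$, and let $w(x)=\sup_{p\in B_R^+}(x\cdot p-w^*(p))$. Both functions are uniformly Lipschitz, and we normalize them to be bounded on the sets involved.

\emph{Step 1: closeness.} Let $\pi$ and $\hat\pi$ be the optimal plans for the truncated problem and for $(\hat f,\hat g)$. Their marginals are $\epsilon$-close in $L^1$, so
\begin{align*}
\int(u_h(x)+v_h(p))\,d\hat\pi-C\epsilon&\le\int(u_h+v_h)\,d\pi=\int x\cdot p\,d\pi\\
&\le\int(w+w^*)\,d\pi\le\int x\cdot p\,d\hat\pi+C\epsilon .
\end{align*}
Thus $\Gamma(x,p)=u_h(x)+v_h(p)-x\cdot p$ satisfies $\int\Gamma\,d\hat\pi\le C\epsilon$.

For $x\in X_h$, we have $u_h(x)\ge x\cdot\tilde p-v_h(\tilde p)$ for every $\tilde p$. We take $\tilde p=p+s\omega$, with $\omega$ the unit vector in the direction $x-Dv_h(p)$, and use the $C^{1,\delta}$ bound for $v_h$. This gives $\Gamma\ge s|x-Dv_h(p)|-Cs^{1+\delta}$ for $0\le s\le1$. Hence, on the support of $\hat\pi$,
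\[
\Gamma\ge c|x-Dv_h(p)|^k\quad\text{if }x\in X_h,\qquad k=\max\{1+1/\delta,\,n+1\}.
\]
The set $\{x\notin X_h\}$ has $\hat\pi$-measure at most $\epsilon$, and $\Gamma$ is bounded. Therefore
\[
\int_{B_R^+}|Dw^*-Dv_h|^kp_n^\beta\,dp\le C\epsilon .
\]
We use Morrey's inequality in $B_R\cap\{p_n>s\}$ and the Lipschitz bounds in the remaining strip. It follows that
\[
\osc_{B_R^+}(w^*-v_h)\le C(\epsilon s^{-\beta})^{1/k}+Cs .
\]
Take $s=\epsilon^{1/(k+\beta)}$ and adjust the additive constant. The set $B_R^+$ contains $\Omega^*$ and lies within distance $Ch^\kappa$ of it. By \eqref{trunc}, we conclude that
\begin{equation}\label{close}
|w^*-v_h|\le Ch^\kappa\ \text{ in }B_R^+,\qquad|w-u_h|\le Ch^\kappa\ \text{ in }B_{R_0}.
\end{equation}

\emph{Step 2: $w$ is a flat solution.} For small $h$, the errors in \eqref{close} are at most $1$. The bounds for $w$ and $w^*$ on fixed balls are then independent of $R_0$ and $R$. In particular, $\partial w(B_1)\subset B_{N_1}$ for a constant $N_1$ independent of $R_0$ and $R$. Conditions (F1) and (F2), with $\mu=\hat a_0/b_0$, follow from the transport property as soon as $Dw^*$ maps $B_{N_1}^+$ into $B_{R_0}$. This is arranged below.

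The density $\hat g$ is log-concave, and $\hat f$ is independent of $x'$ in $B_{R_0}$. If $R_0$ is large, Lemma \ref{pog} gives $w_{ee}\le C$ in $B_1$ for unit vectors $e\perp e_n$.

For the dual estimate we make the target convex. Put
\[
W(p)=\sup_{x\in B_{R_0}^+}\big(x\cdot p-w(x)\big).
\]
This is the potential transporting $\hat g\mathbf 1_{\{Dw^*\in B_{R_0}^+\}}$ to the log-concave density $\hat a_0x_n^\alpha\mathbf 1_{B_{R_0}^+}$, and $W\le w^*$ in $B_R^+$. Choose $M$, independently of $R_0$, so that Lemma \ref{pog} applies to $W$ and $B_{N_1}^+\subset\{W<M\}\cap B_M$. Let $N_2=\max\{\bar R(M),N_1\}$. By convexity, \eqref{close}, and $w_n^*\ge0$, the gradient $Dw^*$ is bounded in $B_{N_2}^+$ by a constant depending only on $N_2$ and the data. We take $R_0$ larger than this constant and than $N_2+2$. Then $W=w^*$ in $B_{N_2}^+$, and the source density equals $b_0p_n^\beta\mathbf 1_{\{p_n>0\}}$ in $B_{N_2}$. Lemma \ref{pog} gives $w^*_{ee}\le C$ in $B_{N_1}^+$.

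Thus (F1)--(F3) hold with the radius $N_1$ and with bounds at most $C$. If these bounds exceed $N_1$, we note that Section \ref{flat} uses the radius in (F1)--(F3) only through the inclusion $\partial w(B_1)\subset B_{N_1}$. Its conclusions hold with constants depending on $N_1$ and on the bounds, and we understand the term flat solution in this sense.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
Estimate \eqref{oblique} is Proposition \ref{obl}. For the expansion, let $w$ be given by Lemma \ref{approx}, with $|u_h-w|\le Ch^{\kappa_1}$ in $B_1$. Put $r=h^{\kappa_1/3}$. Since $u_h\ge0=u_h(0)$ and $w(\cdot,0)$ is uniformly $C^{1,1}$, we have
\[
|w(0)|\le Cr^3,\qquad|D_{x'}w(0)|\le Cr^{3/2}.
\]
By Proposition \ref{flat-exp}, $|u_h-P|\le Cr^{2+\kappa}$ in $Q_r$. This cylinder contains, up to its boundary, the set $\{x_n\ge0,\ P\le cr^2\}$.

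We undo the normalization. Since $L$ is block diagonal, the form \eqref{model} is preserved. The number $t=chr^2$ is a constant times a fixed power of $h$. Hence for every $t\le t_0$ there is a function $P_t$ of the form \eqref{model} such that
\begin{equation}\label{Pt}
|u-P_t|\le Ct^{1+\kappa}\quad\text{in }\{x_n\ge0,\ P_t\le t\}.
\end{equation}
We fix $t_0$ small. The coefficients of $P_{t_0}$ are bounded above and below, uniformly in the boundary point.

On $\{x_n\ge0,\ P_t\le t/4\}$ we have $P_{t/2}<t/2$. Otherwise, along a segment from the origin, we reach a point where $P_{t/2}=t/2$. Both instances of \eqref{Pt} apply there and give $t/2\le t/4+Ct^{1+\kappa}$, which is false. Thus $|P_t-P_{t/2}|\le Ct^{1+\kappa}$ on this set. The two functions have the same homogeneity, so
\[
|P_t-P_{t/2}|\le Ct^\kappa P_t\quad\text{in }\{x_n\ge0\}.
\]
Along $t=2^{-j}t_0$, the functions $P_t$ therefore converge to a function $P$ of the form \eqref{model}, with $A\approx I$, $m\approx1$, and $|P_t-P|\le Ct^\kappa P$. By \eqref{Pt},
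\begin{equation}\label{final}
|u-P|\le CP^{1+\lambda}\quad\text{in }\{x_n\ge0\}\cap B_c ,
\end{equation}
with $\lambda=\kappa$. This is \eqref{expansion} near $x_0$, and the estimate is trivial away from $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
On compact subsets of $X$ the assertions follow from interior regularity. Let $z\in X$ with $d=d_X(z)$ small.

\emph{Step 1: choice of a boundary point.} Let $\bar z$ minimize $u(x)-Tz\cdot x$ over $x\in\partial X$, and use the coordinates above at $\bar z$. Then $D_{x'}u(z)=0$. Comparison with a boundary point nearest to $z$ gives $v(Tz)\le Cd$. Hence $|z|\le Cd^\sigma$ by \eqref{K3} and its starred version.

Put $s=z_n$ and $r=s^{(1+\gamma)/2}$. By convexity, $z'$ minimizes $u(\cdot,s)$. Thus \eqref{final} gives $|z'|\le Cr^{1+\lambda}$. Since $r^2+s^2=o(s)$, \eqref{phi} shows that $d\approx s$.

\emph{Step 2: interior estimates.} Let $\tilde u(x)=r^{-2}u(rx',sx_n)$. The point $z$ corresponds to a point of $B_{1/8}(e_n)$. By \eqref{final} and convexity,
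\[
|\tilde u-P|\le Cr^{2\lambda},\qquad|D\tilde u-DP|\le Cr^\lambda\qquad\text{in }B_{1/2}(e_n).
\]
On the corresponding region, $p=Du$ satisfies $p_n\approx s^\gamma$ and $|p'|\le Cr$, so that $|p|^2=o(s^\gamma)$. It follows from the starred version of \eqref{phi} that $d_Y(Tz)\approx s^\gamma\approx d^\gamma$.

Since $\alpha-\beta\gamma=\gamma-1$, we have $\det D^2\tilde u=\tilde f(x)/\tilde g(D\tilde u)$, where
\[
\tilde f(x)=s^{-\alpha}f(rx',sx_n),\qquad\tilde g(p)=s^{-\beta\gamma}g(rp',s^\gamma p_n),
\]
up to a constant factor coming from the change of coordinates. By \eqref{phi}, these functions are comparable to $1$ and uniformly H\"older continuous on the relevant sets. As $\tilde u$ is close to the uniformly convex function $P$, its sections of a fixed small height centered in $B_{1/4}(e_n)$ lie in $B_{1/2}(e_n)$. Interior regularity and interpolation give
\begin{equation}\label{interior}
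\|\tilde u-P\|_{C^{2,\kappa}(B_{1/4}(e_n))}\le Cr^\kappa .
\end{equation}
Note that $D^2u=J\,D^2\tilde u\,J$, where $J=\diag(I_{n-1},s^{(\gamma-1)/2})$.

\emph{Step 3: the case $\gamma<1$.} Here \eqref{interior} gives $|D^2u(z)|\approx d^{\gamma-1}$. The Sobolev statement follows by integration. To estimate $Tx-Ty$, we move $x$ and $y$ toward a fixed interior point by a distance comparable to $|x-y|$ and join the resulting points by a segment. Integrating $|D^2u|$ along this path gives $|Tx-Ty|\le C|x-y|^\gamma$.

\emph{Step 4: the case $\gamma\ge1$.} Let $H(\bar z)=D^2P(0)$, written in the original coordinates. By \eqref{expansion}, $u$ has at each boundary point a second-order Taylor expansion with Hessian $H$ and remainder $C|x-\bar z|^{2+\kappa}$. Consider two boundary points at a distance $\ell$. Comparing their expansions on a nearby ball of radius $c\ell$ contained in $X$, we see that $H\in C^\kappa(\partial X)$.

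Since $r\le s$, Step 1 and \eqref{interior} give
\[
|z-\bar z|\le Cd,\qquad|D^2u(z)-H(\bar z)|\le Cd^\kappa .
\]
Let $y\in X$ be close to $z$. If $|y-z|\le r^2$, then \eqref{interior} gives
\[
|D^2u(y)-D^2u(z)|\le C(|y-z|/r)^\kappa\le C|y-z|^{\kappa/2}.
\]
If $|y-z|>r^2$, then $d_X(y)+d_X(z)\le C|y-z|^{1/(1+\gamma)}$. In this case we compare $D^2u(y)$ and $D^2u(z)$ with $H(\bar y)$ and $H(\bar z)$, and again obtain the bound $C|y-z|^\kappa$. Hence $D^2u$ is H\"older continuous in $\overline X$.
\end{proof}

\end{document}
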